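\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Einstein Metrics on Connected Sums of $S^2\times S^2$]{Scalar Curvature and the Existence of Einstein Metrics on Connected Sums of $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

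\thanks{2020 {\it Mathematics Subject Classification}. Primary 53C25; Secondary 58E11, 53C18, 83C20}

\begin{abstract}
We prove that every connected sum of copies of $S^2\times S^2$ carries an Einstein metric of positive scalar curvature. Each of these metrics realizes the Sigma constant within a symmetry class, and is built from a solution of the static vacuum equations on a 3-manifold.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction.}

Let $M$ be a closed $n$-manifold. For a metric $g$ with scalar curvature $s$, set
\begin{equation}
\cS(g)=(\vol_g M)^{(2-n)/n}\int_M s\,dV_g,\qquad Y(g)=\inf_{g'\in[g]}\cS(g'),
\end{equation}
where $[g]$ is the conformal class of $g$. The Sigma constant $\sigma(M)$ is the supremum of $Y(g)$. The critical points of $\cS$ are the Einstein metrics, and the idea of obtaining them from this minimax goes back to Yamabe.

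Anderson pursued this idea on 3-manifolds in \cite{An2}, with geometrization as the goal. He studied the degeneration of extremizing sequences by means of the static vacuum Einstein equations and, under a tameness hypothesis, traced it to essential 2-spheres. Geometrization was then proved by Perelman \cite{Pe} using the Ricci flow. See \cite{An3} for the consequences when $\sigma(M)\le0$, and \cite{MWYZ} for recent progress when $\sigma(M)>0$.

In dimension four the existence problem for Einstein metrics is largely open, especially for positive scalar curvature. To our knowledge, the only closed simply connected 4-manifolds known to carry such metrics are
\begin{equation}\label{list}
S^4,\qquad S^2\times S^2,\qquad \mathbb{CP}^2\# k\overline{\mathbb{CP}}{}^2,\quad 0\le k\le 8,
\end{equation}
see \cite{Pa,Ti,CLW}. It is a long-standing question whether there are others, and in particular whether there are infinitely many; \cite{Be} and \cite{An4} give background. Metrics of positive Ricci curvature on connected sums of $S^2\times S^2$ were found by Sha--Yang \cite{SY} and Anderson \cite{An1}.

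Let $X_N$ be the connected sum of $N-1$ copies of $S^2\times S^2$, with $X_1=S^4$. Our main result is the following.

\medskip
\noindent{\bf Main Theorem.}
{\it For every $N\ge1$, the manifold $X_N$ carries a smooth Einstein metric $g_N$ with $\Ric=3g_N$.}
\medskip

The metric $g_N$ solves Yamabe's minimax problem in the presence of symmetry. The 2-torus acts on $X_N$ with orbit space a $2N$-gon. Let $G_N$ be the extension of this action, defined precisely in \S1, generated by $O(2)\times O(2)$ and by a map which rotates the polygon by one side and exchanges the two circles.

\begin{theorem}\label{minimax}
The metric $g_N$ is $G_N$-invariant. Every $G_N$-invariant metric $g'$ on $X_N$ satisfies
\[ Y(g')\le Y(g_N), \]
with equality only if $g'$ is conformally diffeomorphic to $g_N$. Up to scaling and isometry, $g_N$ is the only $G_N$-invariant Einstein metric on $X_N$.
\end{theorem}

The Main Theorem settles the spin case of the existence problem up to homeomorphism. It also shows that positive Einstein metrics in dimension four can collapse, even when the Betti numbers are fixed.

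\begin{corollary}\label{top}
{\rm (i)} A closed simply connected spin 4-manifold is homeomorphic to an Einstein manifold of positive scalar curvature if and only if its signature is zero.

{\rm (ii)} $\vol_{g_N}X_N\to0$ as $N\to\infty$.

{\rm (iii)} For every $N$ there is a rational homology 4-sphere with fundamental group $\mathbb Z/N$ which carries an Einstein metric of positive scalar curvature.
\end{corollary}

There is also a consequence in dimension three. As in \cite{An2}, let $L^*V=D^2V-\Delta V\cdot g-V\Ric$ be the adjoint of the linearized scalar curvature. A metric is {\it static} if $L^*V=0$ for some $V\not\equiv0$, and the components of $\{V=0\}$ are its {\it horizons}. The classical compact regions $\{V\ge0\}$ with positive scalar curvature are those of de Sitter, Schwarzschild--de Sitter and Nariai, and have at most two horizons, cf.\ \cite{BGH,Am}. A solution with three horizons was found numerically in \cite{DGSW}.

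\begin{corollary}\label{static}
For every $N$, the connected sum of $N-1$ copies of $S^2\times S^1$ carries a static metric of scalar curvature $6$, such that $\{V\ge0\}$ is the complement of $N$ balls in $S^3$. For $N\ge3$ this metric is not locally conformally flat.
\end{corollary}

The plan of the proof is as follows. The manifold $X_N$ is the $N$-fold cyclic cover of $S^4$ branched along the Clifford torus. We construct Einstein metrics on $S^4$ with cone angle $2\pi\beta$ along this torus for all $\beta\in(0,1]$, by the continuity method, starting from the round metric. In a conformal gauge on the orbit space, the problem becomes an elliptic system for three functions on $S^2$. This is set up in \S1.

Two facts then drive the argument. The first, proved in \S2, is that every solution is a non-degenerate saddle point of $\cS$: a minimum in the conformal directions and a maximum in the remaining ones. This gives openness. The second, proved in \S3, is that the Gauss curvature of the orbit space is at most $1$. The conformal factor can then concentrate only at the fixed points of the action. By symmetry it would do so at two points at once, and Lichnerowicz's eigenvalue estimate excludes this. The results above are deduced in \S4.

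Several ingredients are borrowed. The ansatz (\ref{ansatz}) is Weyl's, with a cosmological constant. Deformation of the cone angle is the method proposed by Donaldson \cite{Do} for K\"ahler--Einstein metrics; see also \cite{AL} for Einstein metrics with cone angles in dimension four. The construction was suggested by the periodic Schwarzschild metric of Myers \cite{My} and Korotkin--Nicolai \cite{KN}, which we expect to model the sides of the polygon for large $N$, although no gluing is used here. Non-compact Ricci-flat toric 4-manifolds with large second Betti number were constructed by Li--Sun \cite{LS}. We do not address simply connected manifolds that are not spin.

\section{Background Setting and the Reduced Equations.}

In this section we write down an elliptic system on $S^2$ depending on the parameter $\beta$. We show that its solutions are Einstein metrics, and that for $\beta=1/N$ they lift to smooth metrics on $X_N$. Standard linear elliptic theory \cite{GT} is used freely.

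\medskip
{\bf 1.1.} Let $h$ be a metric on a surface, with Gauss curvature $K$, and let $A,B$ be positive functions. Consider
\begin{equation}\label{ansatz}
g=h+A^2d\tau^2+B^2d\phi^2,\qquad \tau,\phi\in\mathbb R/2\pi\mathbb Z .
\end{equation}
Unless indicated otherwise, differential operators and norms are those of $h$. The symbol $\dv$ is the trace of the covariant derivative, and $\Delta=\dv\nabla$. Set
\[ W=AB,\qquad \psi=\tfrac12\log(A/B),\qquad \xi=\nabla\log W,\qquad
F=\la\nabla\log A,\nabla\log B\ra=\tfrac14|\xi|^2-|\nabla\psi|^2 . \]
The Laplacian of $g$ on invariant functions is $Lf=W^{-1}\dv(W\nabla f)$.

The Ricci tensor of $g$ is block diagonal. It has eigenvalues $-L\log A$ and $-L\log B$ along the two circles, and equals $Kh-A^{-1}D^2A-B^{-1}D^2B$ along the surface. The scalar curvature is
\begin{equation}\label{scal}
s=2(K+F)-2W^{-1}\Delta W .
\end{equation}
The circle components of the equation $\Ric=3g$ are
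\begin{equation}\label{fiber}
\Delta W=-6W,\qquad L\psi=0,
\end{equation}
or equivalently $\Delta A=-(3+F)A$ and $\Delta B=-(3+F)B$. When (\ref{fiber}) holds,
\begin{equation}\label{E}
\Ric-3g=(K+F)h+W^{-1}S,\qquad S=-(B\,D^2A+A\,D^2B)_o ,
\end{equation}
where the subscript $o$ denotes the trace-free part. The contracted Bianchi identity then reads
\begin{equation}\label{bianchi}
\dv S=-(K+F)\,dW .
\end{equation}

\medskip
{\bf 1.2.} Let $h_0$ be the round metric on $S^2=\{x^2+y^2+t^2=1\}$. A subscript $0$ refers to $h_0$. The lune $P=\{x,y\ge0\}$ is the orbit space of
\[ S^4=\{(xe^{i\tau},ye^{i\phi},t)\},\qquad g_0=h_0+x^2d\tau^2+y^2d\phi^2 . \]
Its sides are $P_A=P\cap\{x=0\}$ and $P_B=P\cap\{y=0\}$, and its corners are the poles $p_\pm=(0,0,\pm1)$. Its center $c=(1,1,0)/\sqrt2$ corresponds to the Clifford torus. Let $P^o$ be the interior of $P$ with $c$ removed, and let $\cC=\{(\pm1,\pm1,0)/\sqrt2\}$.

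A function on $S^2$ is {\it even} if it is invariant under $x\mapsto-x$ and under $y\mapsto-y$. Such a function is determined by its restriction to $P$. An even function is {\it symmetric} if it is also invariant under $t\mapsto-t$ and under $x\leftrightarrow y$. It is {\it antisymmetric} if it is invariant under $t\mapsto -t$ and changes sign under $x\leftrightarrow y$.

The meromorphic function
\[ \zeta=\frac{i(1+t)^2-(x+iy)^2}{i(1+t)^2+(x+iy)^2} \]
maps $P$ conformally onto the closed unit disc, with $\zeta(c)=0$ and $\zeta(p_\pm)=\pm1$. The area form of $(1+|\zeta|^2)^{-2}|d\zeta|^2$ can be written as $\mu=m\,dA_0$, where $m\ge0$ is smooth and symmetric. Also put
\[ \rho=\big(1-\tfrac12(x+y)^2\big)^{1/2}\big(1-\tfrac12(x-y)^2\big)^{1/2}. \]
Each factor is the sine of the distance to a point of $\cC$, so $\Delta_0\log\rho=-2$ off $\cC$. Moreover $0\le\rho\le1$, $\rho(p_\pm)=1$, and $\rho/|\zeta|$ is smooth and positive near $c$.

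The unknown is a triple $u=(w,\chi,v)$, with $w,v$ symmetric and $\chi$ antisymmetric. Given $\beta\in(0,1]$, it determines a metric (\ref{ansatz}) by
\begin{equation}\label{data}
A=xe^a,\quad B=ye^b,\quad h=\omega h_0,\qquad
a=\tfrac w2+\chi,\quad b=\tfrac w2-\chi,\quad \omega=e^{2v}\rho^{2\beta-2}.
\end{equation}
Thus $h$ has cone angle $2\pi\beta$ at $c$, and
\begin{equation}\label{Kv}
K\omega=2\beta-1-\Delta_0v .
\end{equation}
For $j=0,1,2$ let $\cL_jf=\Delta_0f+j\la\nabla\log|xy|,\nabla f\ra_0$, and let $\gamma=w(p_+)-2v(p_+)$. We study the system
\begin{align}
&\cL_2w+|\nabla w|_0^2-6+6\omega=0,\label{e1}\\
&\cL_1\chi+\la\nabla w,\tfrac12\nabla\log|x/y|+\nabla\chi\ra_0=0,\label{e2}\\
&-\cL_0v+\la\nabla\log|x|,\nabla b\ra_0+\la\nabla\log|y|,\nabla a\ra_0+\la\nabla a,\nabla b\ra_0+2\beta-2-\gamma m=0.\label{e3}
\end{align}
Equations (\ref{e1}) and (\ref{e2}) are (\ref{fiber}), while (\ref{e3}) says that
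\begin{equation}\label{KF}
(K+F)\,dA_h=\gamma\mu .
\end{equation}
The term $\gamma m$ is inserted to make the linearization invertible, and will turn out to vanish. For $\beta=1$, the triple $u=0$ is a solution. It gives the round metric on $S^4$.

Fix $\beta_0\in(0,1)$, $\alpha\in(0,1)$ and $0<\delta<\min(2\beta_0,1)$. From now on $\beta\in[\beta_0,1]$. Let $\cX$ be the Banach space of continuous even functions $f$ which are $C^{2,\alpha}$ off $\cC$, and for which the functions $r^{-\delta}(f(r\zeta)-f(c))$ stay bounded in $C^{2,\alpha}(\{1\le|\zeta|\le2\})$ as $r\to0$. Let $\cY$ be the space of even functions which are $C^\alpha$ off $\cC$, and for which $r^{2-\delta}f(r\zeta)$ stays bounded in $C^\alpha(\{1\le|\zeta|\le2\})$. Subscripts $+$ and $-$ denote the symmetric and antisymmetric subspaces. Set
\[ \mathbb X=\cX_+\times\cX_-\times\cX_+,\qquad \mathbb Y=\cY_+\times\cY_-\times\cY_+ . \]
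Write $\mathcal E(\beta,u)$ for the left sides of (\ref{e1})--(\ref{e3}), and $\mathcal E'$ for the derivative of $\mathcal E$ in $u$. A {\it solution} is an element $u\in\mathbb X$ with $\mathcal E(\beta,u)=0$.

\begin{lemma}\label{fredholm}
{\rm (i)} The operators $\cL_j-1:\cX\to\cY$ are isomorphisms.

{\rm (ii)} The map $\mathcal E:[\beta_0,1]\times\mathbb X\to\mathbb Y$ is $C^1$, and $\mathcal E'$ is Fredholm of index $0$.
\end{lemma}

\pf If $f$ is even, then $\la\nabla x,\nabla f\ra_0$ is odd in $x$. Hence $f\mapsto\la\nabla\log|x|,\nabla f\ra_0$ is bounded from $\cX$ to $\cY$, and likewise for $y$.

An even function lifts to the unit sphere $S^{2j+2}\subset\mathbb R^{j+1}\times\mathbb R^{j+1}\times\mathbb R$, on replacing $x,y$ by the norms of the first two components. Under this lift $\cL_j$ becomes the Laplacian. The lift preserves the classes $C^\alpha$, $C^{1,\alpha}$ and $C^{2,\alpha}$. Indeed, the angular factors in its first and second derivatives multiply expressions such as $f_x$, $f_{xy}$ and $f_{xx}-f_x/x$, which vanish where the angle is undefined.

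Elements of $\cY$ lie in $L^q$ for some $q>1$. So for $k\in\cY$, the equation $(\cL_j-1)f=k$ has a unique solution in $W^{2,q}(S^{2j+2})$. This solution is invariant, and is $C^{2,\alpha}$ away from the preimage of $\cC$. Near $c$ it solves an equation in two variables with smooth coefficients. Since $0<\delta<1$, the Newtonian potential of a function of size $O(\rho^{\delta-2})$ is a constant plus $O(\rho^\delta)$. Schauder estimates on annuli then give $f\in\cX$, proving (i).

For (ii), note that $\cX$ is a Banach algebra acting on $\cY$, and that $\beta\mapsto\rho^{2\beta-2}\in\cY$ is smooth because $\delta<2\beta_0$. Hence $\mathcal E$ is $C^1$. Terms of the form $\omega\dot v$ and $\la\nabla f,\nabla\dot f\ra_0$ with $f\in\cX$ fixed gain both regularity and decay at $c$, so they define compact operators. Modulo compact operators, $\mathcal E'$ is therefore lower triangular with diagonal entries $\cL_2-1$, $\cL_1-1$, $-(\cL_0-1)$. Now apply (i).
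\qed

\begin{lemma}\label{gradient}
Let $u$ be a solution. Let $f$ be a component of $u$, a component of an element of $\ker\mathcal E'$, or an eigenfunction of $L$ lying in $\cX$. Then $f$ is smooth in $P^o$ and $|\nabla f|$ is bounded. If $f$ is symmetric, then $|\nabla f|\to0$ at $c$.
\end{lemma}

\pf Only the behavior at $c$ needs proof. Suppose that the $h_0$-gradients of all the functions involved are $O(\rho^{\epsilon-1})$, with $0<\epsilon<1$; this holds for $\epsilon=\delta$. The equations give $\Delta_0f=O(\rho^{2\epsilon-2})+O(\rho^{2\beta-2})$. So the gradients are $O(\rho^{\epsilon'-1})$ for all $\epsilon'<\min(2\epsilon,2\beta,1)$. After finitely many steps this holds for all $\epsilon'<\min(2\beta,1)$.

If $\beta<1$, take $\epsilon'>\beta$. Then $|\nabla f|\le C\rho^{1-\beta}|\nabla f|_0\to0$. If $\beta=1$, one more step gives $f\in C^1$, and a symmetric $C^1$ function has a critical point at $c$.
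\qed
\smallskip

In particular, $F$ is bounded on $P$. We will repeatedly use Lipschitz cutoff functions $0\le\eta_i\le1$, compactly supported in $P^o$ and eventually equal to $1$ on each compact subset of $P^o$, such that
\begin{equation}\label{cutoff}
\int_P W|\nabla\eta_i|^2\,dA_h\to0 .
\end{equation}
The usual logarithmic cutoffs at $c$ and along the sides have this property, since $W\le Cxy$ and the integral is conformally invariant.

\medskip
{\bf 1.3.} The system does not contain the equation $S=0$, nor the conditions for smoothness along the sides. The next result shows that they hold automatically.

\begin{proposition}\label{einstein}
If $u$ is a solution, then $\gamma=0$, $\Ric=3g$ over $P^o$, and
\begin{equation}\label{rods}
|\nabla A|=1\ \text{ on }P_A,\qquad |\nabla B|=1\ \text{ on }P_B .
\end{equation}
If moreover $\dot u=(\dot w,\dot\chi,\dot v)\in\ker\mathcal E'$, then $\dot\gamma=0$, $\dot v=\dot a$ on $P_A$, and $\dot v=\dot b$ on $P_B$.
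\end{proposition}

\pf For any $u\in\mathbb X$, the tensor $S$ in (\ref{E}) is continuous on $P\setminus\{c\}$ and has the following two properties.

(a) Let $e$ be a unit tangent and $n$ the inward unit normal along $P_A$. Since $A$ is odd in $x$, one has $D^2A(e,e)=D^2A(n,n)=0$ there. Hence
\[ S(n,n)=0,\qquad S(e,n)=-B\,e(|\nabla A|)\quad\text{on }P_A, \]
and similarly on $P_B$.

(b) In the coordinate $\zeta$, the components of $S$ are $O(|\zeta|^{\delta-2})$ near $c$ and are bounded near the corners. The first statement follows from the definition of $\cX$. For the second, let $d$ be the distance to the corner. Evenness gives $|A|+|B|+|D^2A|+|D^2B|=O(d)$. Thus $|S|=O(d^2)$, while $|d\zeta|$ is comparable to $d$.

Let $Z=|\zeta|\,\partial/\partial|\zeta|$. This vector field is conformal, and is normal to the sides. As $S$ is trace-free, (\ref{bianchi}) and (\ref{KF}) give
\[ \dv(S(Z))\,dA_h=-\gamma\,Z(W)\,\mu . \]
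Integrate over $P$. By (a) and (b) there are no boundary terms. Since $W=0$ on $\partial P$,
\[ 0=-\gamma\int_PZ(W)\,\mu=2\gamma\int_PW\,\frac{1-|\zeta|^2}{1+|\zeta|^2}\,\mu . \]
Hence $\gamma=0$, and so $K+F=0$ and $\dv S=0$.

It follows that $S=\operatorname{Re}(Q\,d\zeta^2)$ with $Q$ holomorphic on $P^o$. By (b), $\zeta^2Q$ is bounded and tends to $0$ at $c$. Its real part is $S(Z,Z)$, which by (a) vanishes on the unit circle away from $\pm1$. So $Q=0$, and $g$ is Einstein.

By (a) again, $|\nabla A|=e^{a-v}\rho^{1-\beta}$ is constant along $P_A$. At $p_+$ one has $\rho=1$ and, by antisymmetry, $\chi=0$. The constant is therefore $e^{\gamma/2}=1$. The same holds for $B$.

For the last statement, differentiate along the family $u+\epsilon\dot u$ at $\epsilon=0$. Since $\Ric-3g=0$ at $\epsilon=0$, its derivative satisfies the Bianchi identity of $g$. This derivative has no circle components, and equals $\dot\gamma(m/\omega)h+W^{-1}\dot S$. Properties (a) and (b) can be differentiated in $\epsilon$. The argument above then gives $\dot\gamma=0$ and $\dot S=0$, and shows that the derivatives of $|\nabla A|$ on $P_A$ and of $|\nabla B|$ on $P_B$ vanish. This is the assertion.
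\qed
\smallskip

Let $P_N$ be the closed unit disc with coordinate $\hat\zeta$, mapped onto $P$ by $\zeta=\hat\zeta^N$. It is a polygon with $2N$ sides, lying alternately over $P_A$ and $P_B$; call them $A$-sides and $B$-sides. Form the quotient of $P_N\times T^2$ in which the $\tau$-circle is collapsed over the $A$-sides and the $\phi$-circle over the $B$-sides. This is a branched cover of $S^4$, with smooth coordinates $(\hat\zeta,\tau,\phi)$ near the branch locus.

We claim that this manifold is $X_N$, cf.\ \cite{OR}. For $N=1$ it is $S^4$, and for $N=2$ it is $S^2\times S^2$. For $N\ge3$, take an arc in $P_N$ which cuts off three consecutive corners. It joins an $A$-side to a $B$-side, so its preimage is a 3-sphere. Cutting along this sphere and capping with balls splits the manifold as $X_{N-1}\#X_2$, and the claim follows by induction.

The group $G_N$ is generated by $O(2)\times O(2)$, acting on $(\tau,\phi)$, and by
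\begin{equation}\label{rot}
(\hat\zeta,\tau,\phi)\mapsto(e^{i\pi/N}\hat\zeta,\phi,\tau).
\end{equation}

\begin{proposition}\label{smooth}
A solution with $\beta=1/N$ gives a smooth $G_N$-invariant metric on $X_N$ with $\Ric=3g$.
\end{proposition}

\pf The map (\ref{rot}) covers $(x,y,t)\mapsto(y,x,-t)$ on $P$, which preserves $h$ and exchanges $A$ and $B$. So the lift of $g$ is $G_N$-invariant.

Near $\hat\zeta=0$ one has $h=e^{2\nu}|d\hat\zeta|^2$ with $\nu$ continuous. On the punctured disc,
\[ \Delta A=-(3+F)A,\qquad \Delta B=-(3+F)B,\qquad \Delta\nu=-K=F , \]
and $F$ is bounded. The puncture is thus removable, and $A,B,\nu$ are smooth by elliptic regularity.

Away from the branch locus, write
\[ g=\omega g_0+(e^{2a}-\omega)\,x^2d\tau^2+(e^{2b}-\omega)\,y^2d\phi^2 . \]
The function $e^{2a}-\omega$ is even and $C^{2,\alpha}$, and vanishes on $\{x=0\}$ by (\ref{rods}). Hence it vanishes there to second order. The $j$-th derivatives of the tensor $x^2d\tau^2$ on $S^4$ are $O(x^{-j})$, so the product is $C^{1,1}$. The same holds for the last term.

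Thus $g$ is $C^{1,1}$ and is Einstein almost everywhere. In harmonic coordinates it is a $W^{2,q}$ solution, for all $q<\infty$, of the elliptic form of the Einstein equations, and so it is real-analytic \cite{DK}. The harmonic atlas is $C^2$-compatible with the given one. Smooth actions of a compact group which are $C^1$-equivalent are smoothly equivalent \cite{Pl}, so after an equivariant change of coordinates $g$ is smooth on $X_N$.
\qed

\section{The Linearization at a Solution.}

The aim of this section is to show that $\mathcal E'$ is invertible at every solution. Fix a solution $u$ and let $dV=W\,dA_h$. Integrals are over $P$, and a bar denotes the average with respect to $dV$.

The first lemma is Lichnerowicz's estimate, which is not affected by the cone.

\begin{lemma}\label{lich}
Every function $\varphi$ of finite energy on $P$ satisfies
\begin{equation}\label{poincare}
\int|\nabla\varphi|^2dV\ge4\int(\varphi-\bar\varphi)^2dV .
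\end{equation}
If $\varphi$ is symmetric, equality holds only when $\varphi$ is constant.
\end{lemma}

\pf The left side of (\ref{poincare}) is comparable to the Dirichlet integral on the round $S^4$, and $\omega\in L^q(S^2)$ for some $q>1$. So $L$ has discrete spectrum on invariant functions. Let $L\varphi=-\lambda\varphi$ with $\lambda>0$. Then $\cL_1\varphi+\la\nabla w,\nabla\varphi\ra_0=-\lambda\omega\varphi$, so $\varphi\in\cX$ by elliptic regularity. By Lemma \ref{gradient}, $|\nabla\varphi|$ is bounded.

The Bochner formula for $g$ is
\[ \tfrac12L|\nabla\varphi|^2=|D_g^2\varphi|^2+(3-\lambda)|\nabla\varphi|^2 . \]
Multiply by $\eta_i^2$ and integrate. The left side is at most $2\sup|\nabla\varphi|\,\|\nabla\eta_i\|_2\,\|\eta_iD^2_g\varphi\|_2$. By (\ref{cutoff}) we obtain
\[ \int|D_g^2\varphi|^2dV\le\lambda(\lambda-3)\int\varphi^2dV . \]
Since $|D_g^2\varphi|^2\ge\lambda^2\varphi^2/4$, it follows that $\lambda\ge4$, and that $D_g^2\varphi=-\varphi g$ if $\lambda=4$.

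In the latter case $|\nabla\varphi|^2+\varphi^2$ is constant, and the $\tau\tau$-component of the equation is $\la\nabla\log A,\nabla\varphi\ra=-\varphi$. If $\varphi$ is symmetric, then $|\nabla\varphi|\to0$ at $c$, while $|\nabla\log A|$ stays bounded. So $\varphi(c)=0$, the constant is zero, and $\varphi=0$.
\qed
\smallskip

The next identity shows how the conditions along the sides cancel the boundary terms.

\begin{lemma}\label{green}
Let $\varphi,f,k\in\cX$, with $f=k$ on $P_A$ and $f=-k$ on $P_B$. Then
\begin{equation}\label{star}
\int\varphi\,\big(\Delta f+2\la\nabla\psi,\nabla k\ra\big)\,dV
=\int f\,\Delta(\varphi W)\,dA_h-2\int k\,\la\nabla\psi,\nabla\varphi\ra\,dV .
\end{equation}
In particular, taking $\varphi=1$,
\begin{equation}\label{star1}
\int\big(\Delta f+2\la\nabla\psi,\nabla k\ra\big)\,dV=-6\int f\,dV .
\end{equation}
\end{lemma}

\pf Integrate both terms by parts, using $\dv(W\nabla\psi)=0$. Nothing is contributed at $c$, where the $h_0$-gradients are $O(\rho^{\delta-1})$. The first term produces the boundary integral $\int_{\partial P}\varphi f|\nabla W|$. The field $2W\nabla\psi=B\nabla A-A\nabla B$ equals $\nabla W$ on $P_A$ and $-\nabla W$ on $P_B$. So the second term produces
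\[ -\int_{P_A}\varphi k|\nabla W|+\int_{P_B}\varphi k|\nabla W|=-\int_{\partial P}\varphi f|\nabla W| . \]
The two boundary integrals cancel.
\qed

\begin{proposition}\label{open}
At every solution, $\mathcal E':\mathbb X\to\mathbb Y$ is an isomorphism.
\end{proposition}

\pf By Lemma \ref{fredholm}, it suffices to show that the kernel is trivial. Let $(\dot w,\dot\chi,\dot v)$ be in the kernel, and put
\[ \varphi=\tfrac12\dot w,\qquad f=\dot v-\varphi,\qquad k=\dot\chi . \]
Thus $\varphi$ is the conformal part of the variation of $g$. By Proposition \ref{einstein}, $\dot\gamma=0$, and $f,k$ satisfy the hypothesis of Lemma \ref{green}. The linearizations of (\ref{fiber}) and (\ref{KF}) are
\begin{gather}
\Delta(\varphi W)=-6W(2\varphi+f),\quad\text{i.e.}\quad \Delta\varphi+2\la\xi,\nabla\varphi\ra=-6(\varphi+f),\label{l1}\\
Lk+2\la\nabla\psi,\nabla\varphi\ra=0,\label{l2}\\
\Delta f+2\la\nabla\psi,\nabla k\ra=\la\xi,\nabla\varphi\ra-\Delta\varphi .\label{l3}
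\end{gather}
The right side of (\ref{l3}) equals $2(\Delta\varphi+2\la\xi,\nabla\varphi\ra)-3L\varphi$. So by (\ref{l1}),
\begin{equation}\label{l4}
\Delta f+2\la\nabla\psi,\nabla k\ra=-3L\varphi-12(\varphi+f).
\end{equation}
Integrating (\ref{l4}) and using (\ref{star1}) gives $\bar f=-2\bar\varphi$.

Next multiply (\ref{l4}) by $\varphi$ and integrate. By (\ref{star}), (\ref{l1}) and (\ref{l2}), the left side becomes
\[ \int\big(-12\varphi f-6f^2-|\nabla k|^2\big)\,dV . \]
The right side becomes $\int(3|\nabla\varphi|^2-12\varphi^2-12\varphi f)\,dV$. Since $12\bar\varphi^2=3\bar f^2$, the result may be written as
\begin{equation}\label{saddle}
3\int\big(|\nabla\varphi|^2-4(\varphi-\bar\varphi)^2\big)dV+\int\big(6f^2-3\bar f^2\big)dV+\int|\nabla k|^2dV=0 .
\end{equation}
All three integrals are non-negative, and the second is at least $3\int f^2dV$. Hence $f=0$, and so $\bar\varphi=0$. The function $k$ is constant and antisymmetric, so $k=0$. Finally $\varphi=0$, by the equality case of Lemma \ref{lich}.
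\qed

\section{Curvature Bounds and Non-Concentration.}

In this section we show that the set of solutions with $\beta\in[\beta_0,1]$ is compact. The main step is the upper bound for $v$ in Theorem \ref{vbound}. It rests on two pointwise estimates, which do not involve $\beta$. Throughout the section $u$ is a solution, so that $K=-F$ and
\begin{equation}\label{DA}
\Delta A=(K-3)A,\qquad \Delta B=(K-3)B .
\end{equation}

\begin{lemma}\label{K1}
The Gauss curvature of $h$ satisfies $K\le1$.
\end{lemma}

\pf Let $\kappa=1-K=1+F$, which is bounded. By (\ref{DA}) and $S=0$, there is a trace-free tensor $T$ such that
\[ D^2A=A\big(T-(1+\tfrac\kappa2)h\big),\qquad D^2B=B\big(-T-(1+\tfrac\kappa2)h\big). \]
The Ricci identity $\dv D^2A=\nabla\Delta A+K\nabla A$, and the same identity for $B$, give
\begin{align*}
\dv T+T(\nabla\log A)&=-\tfrac12\nabla\kappa-\tfrac32\kappa\nabla\log A,\\
-\dv T-T(\nabla\log B)&=-\tfrac12\nabla\kappa-\tfrac32\kappa\nabla\log B .
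\end{align*}
Their sum and difference are
\begin{equation}\label{T}
\nabla\kappa+\tfrac32\kappa\,\xi=-2T(\nabla\psi),\qquad 2\dv T+T(\xi)=-3\kappa\nabla\psi .
\end{equation}
We also have $\dv\xi=-6-|\xi|^2$ and $\la T,D^2\psi\ra=|T|^2-T(\xi,\nabla\psi)$. Taking the divergence of the first equation in (\ref{T}) and using the second,
\[ \Delta\kappa+\tfrac32\la\xi,\nabla\kappa\ra-\tfrac32\kappa(6+|\xi|^2)=3T(\xi,\nabla\psi)+3\kappa|\nabla\psi|^2-2|T|^2 . \]
By the first equation again, $3T(\xi,\nabla\psi)=-\frac32\la\xi,\nabla\kappa\ra-\frac94\kappa|\xi|^2$. Since $\frac14|\xi|^2-|\nabla\psi|^2=\kappa-1$, we arrive at
\begin{equation}\label{kappa}
W^{-3}\dv(W^3\nabla\kappa)=3\kappa(4-\kappa)-2|T|^2 .
\end{equation}
Let $\kappa_-=\max(-\kappa,0)$. Multiply (\ref{kappa}) by $W^3\eta_i^2\kappa_-$ and integrate by parts. This gives
\[ 12\int W^3\eta_i^2\kappa_-^2\,dA_h\le\int W^3\kappa_-^2|\nabla\eta_i|^2dA_h . \]
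The right side tends to $0$ by (\ref{cutoff}), so $\kappa_-=0$.
\qed
\smallskip

The second estimate is the standard gradient bound for static potentials, cf.\ \cite{BGH,Am}.

\begin{lemma}\label{A1}
One has $|\nabla A|^2+A^2\le1$ and $|\nabla B|^2+B^2\le1$.
\end{lemma}

\pf Let $\tilde g=h+B^2d\phi^2$. The Einstein equations for $g=\tilde g+A^2d\tau^2$ are
\begin{equation}\label{stat}
D^2_{\tilde g}A=A(\Ric_{\tilde g}-3\tilde g),\qquad \Delta_{\tilde g}A=-3A .
\end{equation}
So $\tilde g$ has scalar curvature $6$. Its trace-free Ricci curvature $z$ is divergence-free, and $D^2_{\tilde g}A+A\tilde g=Az$. For $\Pi=|\nabla A|^2+A^2$ this gives $A^{-1}\nabla\Pi=2z(\nabla A)$, whose $\tilde g$-divergence is $2A|z|^2$. Hence
\[ \dv\big(BA^{-1}\nabla\Pi\big)\ge0\quad\text{on }P^o . \]
The function $\Pi$ is bounded, and equals $1$ on $P_A$ by (\ref{rods}). For $\epsilon>0$, the function $\Pi_\epsilon=\max(\Pi-1-\epsilon,0)$ thus vanishes near $P_A$, and on its support $B/A$ is bounded by a multiple of $W$. Testing against $\eta_i^2\Pi_\epsilon$ and using (\ref{cutoff}) gives $\nabla\Pi_\epsilon=0$. So $\Pi_\epsilon=0$. The estimate for $B$ follows by symmetry.
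\qed
\smallskip

In the rest of this section, $C$ denotes large constants and $c_o$ small positive constants, which do not depend on the solution or on $\beta\in[\beta_0,1]$.

\begin{theorem}\label{vbound}
Every solution satisfies $v\le C$.
\end{theorem}

\pf We work on the whole sphere $S^2$, in three steps.

\smallskip
{\bf Step 1. An area bound away from the poles.} By (\ref{DA}) and Lemma \ref{K1}, $A$ is a positive solution of $\Delta_0A\le-2\omega A$ on the hemisphere $\{x>0\}$. This holds in the sense of distributions across $\cC$, since $A\in W^{2,q}$ for some $q>1$. Consequently
\[ 2\int\omega\varphi^2\,dA_0\le\int|\nabla\varphi|_0^2\,dA_0 \]
for all $\varphi$ compactly supported in this hemisphere. The same is true for $\{x<0\}$, $\{y>0\}$ and $\{y<0\}$.

If a point $o$ is at $h_0$-distance $d$ from $\{p_+,p_-\}$, then the ball $B_o(d/3)$ lies in one of these four hemispheres. Taking $\varphi$ to be a logarithmic cutoff gives
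\begin{equation}\label{area}
\int_{B_o(r)}\omega\,dA_0\le\frac{C}{\log(d/3r)},\qquad 0<r<d/3 .
\end{equation}

\smallskip
{\bf Step 2. The bound away from the poles.} We follow the argument of Brezis--Merle \cite{BM}. Their Theorem 1 implies that if $-\Delta v_1=f$ on a disc and $v_1=0$ on its boundary, then the integral of $\exp(2\pi|v_1|/\|f\|_{L^1})$ is bounded by a constant depending only on the disc.

By (\ref{Kv}) and Lemma \ref{K1}, $-\Delta_0v\le\omega+1$. Fix $o\ne p_\pm$. On $B_o(r)$, let $v_1\ge0$ solve $-\Delta_0v_1=\omega+1$ with zero boundary values. Given $q<\infty$, (\ref{area}) shows that $e^{v_1}$ is bounded in $L^q$, provided $r=r(q,d)$ is small.

The function $v_2=v-v_1$ is subharmonic, and $e^{2v_2}\le e^{2v}\le\omega$. So $v_2\le C$ on $B_o(r/2)$, by the mean value inequality. There $\omega\le Ce^{2v_1}\rho^{2\beta_0-2}$. If $q$ is large in terms of $\beta_0$, it follows that $\omega$ is bounded in $L^{q'}(B_o(r/2))$ for some $q'>1$. Hence $v_1\le C$ on $B_o(r/4)$. Thus $v$ is uniformly bounded above on each compact subset of $S^2\setminus\{p_\pm\}$.

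\smallskip
{\bf Step 3. The poles.} Suppose there is a sequence of solutions with $\max v_i=v_i(o_i)\to\infty$. By Step 2 and symmetry, we may assume $o_i\to p_+$. Let $\epsilon_i=e^{-v_i(o_i)}$, and use the conformal coordinates
\[ \theta=(\theta_1,\theta_2)=\frac{(x,y)}{\epsilon_i(1+t)} \]
on the discs $\{|\theta|\le R_i\}$, where $R_i=1/(10\epsilon_i)$. Write $h_i=e^{2\nu_i}|d\theta|^2$, and let $\Delta_\theta$ be the Euclidean Laplacian. Then
\[ \nu_i\le C,\qquad \nu_i(o_i)\ge-C,\qquad \Delta_\theta\nu_i=-K_ie^{2\nu_i}\ge-C . \]
By the mean value inequality and Jensen's inequality, the unit $\theta$-disc about $o_i$ has $h_i$-area at least $c_o$. Comparison with (\ref{area}) shows that $\theta(o_i)$ stays bounded.

The functions $\nu_i+C|\theta|^2$ are therefore subharmonic, locally bounded above, and bounded below at points of a fixed compact set. Such a sequence is bounded in $W^{1,1}_{loc}$, and its Laplacians have locally bounded mass. This has two consequences. First, $\int|K_i|\,dA_{h_i}$ is bounded on each compact set. Second, by Jensen's inequality, each fixed disc has $h_i$-area, and each fixed segment has $h_i$-length, bounded below.

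By Lemma \ref{A1}, the functions $A_i$ are uniformly bounded and uniformly Lipschitz in $\theta$. A subsequence converges locally uniformly to a function $A_\infty$, which is non-negative and superharmonic on $\{\theta_1>0\}$. We claim that $A_\infty\not\equiv0$. Fix a smooth compactly supported $\varphi\ge0$ equal to $1$ on the unit disc. Green's formula, (\ref{rods}) and (\ref{DA}) give
\[ c_o\le\int_{\{\theta_1=0\}}\varphi\,e^{\nu_i}\,d\theta_2
=\int_{\{\theta_1>0\}}\big(A_i\Delta_\theta\varphi+\varphi\,(3-K_i)e^{2\nu_i}A_i\big)\,d\theta
\le C\sup_{\operatorname{supp}\varphi}|A_i| . \]
This proves the claim. So $A_\infty>0$ on $\{\theta_1>0\}$, and likewise $B_\infty>0$ on $\{\theta_2>0\}$. It follows that
\begin{equation}\label{mass}
\int_{P\cap\{|\theta|\le1\}}W_i\,dA_{h_i}\ge c_o .
\end{equation}

Now let $\varphi_i$ be the logarithmic cutoff equal to $1$ on $\{|\theta|\le1\}$ and to $0$ on $\{|\theta|=R_i\}$. Extend it to $P$ so that it is odd under $t\mapsto-t$ and vanishes outside the two polar discs. Then $\bar\varphi_i=0$. Since $W_i\le1$ by Lemma \ref{A1},
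\[ \int|\nabla\varphi_i|^2dV\le\frac C{\log R_i}\to0 . \]
But $\int\varphi_i^2\,dV\ge c_o$ by (\ref{mass}). This contradicts (\ref{poincare}).
\qed
\smallskip

The remaining estimates are linear, because the system is triangular.

\begin{proposition}\label{closed}
The set of pairs $(\beta,u)\in[\beta_0,1]\times\mathbb X$ with $\mathcal E(\beta,u)=0$ is compact.
\end{proposition}

\pf Fix $\delta'$ with $\delta<\delta'<\min(2\beta_0,1)$. Call an even function {\it controlled} if, for every $\alpha'<1$, it is uniformly bounded in the space defined like $\cX$, but with $C^{1,\alpha'}$ and $\delta'$ in place of $C^{2,\alpha}$ and $\delta$. If $f$ is controlled, then away from $\cC$
\[ |\la\nabla\log|x|,\nabla f\ra_0|\le C_{\alpha'}|x|^{\alpha'-1}\quad\text{for all }\alpha'<1 , \]
and similarly for $y$. These terms are thus bounded in every $L^q$ away from $\cC$, both on $S^2$ and on $S^4$.

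Equation (\ref{e1}) is the linear equation
\begin{equation}\label{ew}
\cL_2e^w=6(1-\omega)e^w ,
\end{equation}
and $0<\omega\le C\rho^{2\beta_0-2}$ by Theorem \ref{vbound}. Apply the Harnack inequality and $W^{2,q}$ estimates on $S^6$ away from $\cC$, and in two variables near $\cC$. They show that $\tilde w=w-w(p_+)$ is controlled.

On $S^4$, equation (\ref{e2}) is
\[ \dv_{g_0}\big(e^{\tilde w}\nabla\chi\big)=-\tfrac12e^{\tilde w}\la\nabla\tilde w,\nabla\log|x/y|\ra_0 . \]
The right side is bounded in every $L^q$ away from $\cC$, and is $O(\rho^{\delta'-1})$ near $\cC$. Since $\chi$ has mean zero by antisymmetry, it is bounded in $W^{1,2}(S^4)$. Elliptic estimates then show that $\chi$ is controlled.

In (\ref{e3}) we have $\gamma=0$. So $\Delta_0v$ is bounded in every $L^q$ away from $\cC$, and is $O(\rho^{\delta'-2})$ near $\cC$. Hence $v-v(p_+)$ is controlled.

It remains to bound the two constants. Integrating (\ref{ew}) over $S^6$ gives $\int\omega\,dA_0\ge c_o$, so $\sup v\ge-C$. With Theorem \ref{vbound}, this bounds $v(p_+)$, and hence also $w(p_+)=2v(p_+)$.

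Finally, apply Lemma \ref{fredholm}(i) with exponents $\alpha'>\alpha$ and $\delta'$, to (\ref{e1}), (\ref{e2}) and (\ref{e3}) in turn. This bounds $u$ in a space that embeds compactly in $\mathbb X$.
\qed

\section{Existence, Uniqueness and Applications.}

We now assemble the results and prove the statements of \S0.

\medskip
{\bf 4.1.} The following result includes the cone metrics used along the way.

\begin{theorem}\label{cone}
For every $\beta\in(0,1]$, the system (\ref{e1})--(\ref{e3}) has a solution. Thus $S^4$ carries an Einstein metric with $\Ric=3g$ and cone angle $2\pi\beta$ along the Clifford torus.
\end{theorem}

\pf Let $\beta_0\in(0,1)$ be arbitrary, and let $I\subset[\beta_0,1]$ be the set of parameters for which a solution exists. It contains $1$. It is open by Proposition \ref{open} and the implicit function theorem, and closed by Proposition \ref{closed}. So $I=[\beta_0,1]$. The metric is Einstein by Proposition \ref{einstein}.
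\qed
\smallskip

The Main Theorem follows from Theorem \ref{cone} with $\beta=1/N$, together with Proposition \ref{smooth}.

\medskip
{\bf 4.2. Proof of Theorem \ref{minimax}.} We use Obata's theorem \cite{Ob}: an Einstein metric minimizes $\cS$ in its conformal class, and every metric of constant scalar curvature in that class is isometric to a multiple of it.

Let $g$ be any $G_N$-invariant metric on $X_N$ with $\Ric=3g$, and let $g'$ be any $G_N$-invariant metric. The reflections $\tau\mapsto-\tau$ and $\phi\mapsto-\phi$ force both to have the form (\ref{ansatz}) over $P_N$. The fixed set of $(\tau,\phi)\mapsto(-\tau,-\phi)$ is a smooth closed surface $\Sigma$, made of four copies of $P_N$. The data $(h,A,B)$ and $(h',A',B')$ extend smoothly to $\Sigma$ by reflection, and satisfy (\ref{rods}) on the corresponding sides.

For either metric, map $P_N$ conformally onto the unit disc, sending the center to $0$. The symmetry (\ref{rot}) becomes a Euclidean rotation, so the corners go to the vertices of a regular $2N$-gon. Hence there is a conformal map $(P_N,h)\to(P_N,h')$ preserving each side. By reflection it extends to a conformal diffeomorphism of $\Sigma$. After pulling back by this map, we may assume that $h'$ is conformal to $h$.

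The quotient $W/W'$ is smooth, positive and even across the sides. So $\hat g=(W/W')g'$ is a smooth metric conformal to $g'$, and
\[ \hat g=e^{2f}h+e^{2k}A^2d\tau^2+e^{-2k}B^2d\phi^2 \]
for some functions $f,k$. Both $g$ and $\hat g$ satisfy (\ref{rods}), so $f=k$ on the $A$-sides and $f=-k$ on the $B$-sides. By (\ref{scal}), the scalar curvature of $\hat g$ is given by
\[ e^{2f}\hat s=12-2\big(\Delta f+2\la\nabla\psi,\nabla k\ra\big)-2|\nabla k|^2 . \]
The proof of (\ref{star1}) applies without change on $P_N$. Writing $\mathcal V=\vol_gX_N$, we obtain
\[ \int_{X_N}\hat s\,dV_{\hat g}=12\,\mathcal V\,(1+\bar f)-2\int_{X_N}|\nabla k|^2dV_g . \]
Jensen's inequality gives $\vol_{\hat g}X_N\ge\mathcal Ve^{2\bar f}$. Therefore
\begin{equation}\label{concave}
Y(g')\le\cS(\hat g)\le12\,\mathcal V^{1/2}\max(0,1+\bar f)\,e^{-\bar f}\le12\,\mathcal V^{1/2}=Y(g).
\end{equation}
If equality holds throughout, then $f$ is constant with $\bar f=0$, and $k$ is constant. The conditions along the sides give $k=0$, so $\hat g=g$. Taking $g=g_N$ proves the inequality in Theorem \ref{minimax} and its equality case.

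Suppose finally that $g'$ is Einstein. It has non-parallel Killing fields, so its Einstein constant is positive by Bochner's theorem, and we may scale so that $\Ric=3g'$. Then (\ref{concave}) also holds with the roles of $g_N$ and $g'$ exchanged. So equality holds, and $g'$ is conformal to $g_N$. By Obata's theorem they are isometric.
\qed

\begin{remark}
In particular $g_1$ is the round metric and $g_2$ is the product metric on $S^2\times S^2$. So the family in Theorem \ref{cone} passes through the quotient of the product metric at $\beta=\frac12$. Theorem \ref{minimax} concerns invariant metrics only, and does not assert that $g_N$ realizes $\sigma(X_N)$.
\end{remark}

\medskip
{\bf 4.3. Proof of Corollary \ref{top}.} (i) A smooth closed simply connected spin 4-manifold of signature zero has an even intersection form which is trivial or indefinite. The form is thus a sum of hyperbolic planes, and by Freedman's theorem \cite{Fr} the manifold is homeomorphic to some $X_N$. Conversely, being spin is a homeomorphism invariant, and a spin 4-manifold of positive scalar curvature has signature zero by Lichnerowicz's theorem, cf.\ \cite{Be}.

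(ii) By Myers' theorem, $g_N$ has diameter at most $\pi$. Cheeger and Naber \cite{CN} proved that closed 4-manifolds with a two-sided bound on Ricci curvature, an upper bound on diameter and a positive lower bound on volume fall into finitely many diffeomorphism types. Since $\chi(X_N)=2N$, the volumes tend to $0$.

(iii) The map
\[ (\hat\zeta,\tau,\phi)\mapsto(e^{2\pi i/N}\hat\zeta,\ \tau+2\pi/N,\ \phi) \]
is an orientation-preserving isometry of $g_N$ of order $N$. Its non-trivial powers move every point of $P_N$ except the center, and act by non-trivial translations on the torus over the center. So the action is free. The quotient is an orientable Einstein manifold with fundamental group $\mathbb Z/N$ and Euler characteristic $2$. Hence $b_1=b_2=b_3=0$.
\qed

\medskip
{\bf 4.4. Proof of Corollary \ref{static}.} Let $M_N\subset X_N$ be the fixed set of the isometry $\tau\mapsto-\tau$. It is a closed totally geodesic hypersurface. It is the double of the 3-manifold $\Omega_N$ obtained from $P_N\times S^1$ by collapsing the $\phi$-circle over the $B$-sides. The boundary of $\Omega_N$ consists of $N$ spheres, one over each $A$-side.

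Capping these spheres with balls produces a disc times a circle, with the circle collapsed over the whole boundary of the disc. This is $S^3$. So $\Omega_N$ is the complement of $N$ balls in $S^3$, and $M_N$ is the connected sum of $N-1$ copies of $S^2\times S^1$.

The normal component $V$ of the Killing field $\partial_\tau$ is a smooth function on $M_N$, equal to $A$ on one half and to $-A$ on the other. By (\ref{stat}), the induced metric has scalar curvature $6$, and $L^*V=0$.

By the classification of Kobayashi \cite{Ko} and Lafontaine \cite{La}, a closed locally conformally flat static 3-manifold of positive scalar curvature is covered by $S^3$ or by $S^2\times\mathbb R$. For $N\ge3$ the group $\pi_1(M_N)$ is free and non-abelian, so this is not the case for $M_N$.
\qed


\end{document}
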